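# Fundamental groups which occur in infinitely many characteristics but not in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finitely generated nilpotent groups are constructed for which one can list the characteristics $p$ in which the prime-to-$p$ completion is the fundamental group of a smooth projective variety. The list never contains $0$, but it may contain any given prime and may have density arbitrarily close to one. Thus the prime-to-$p$ fundamental groups of characteristic $p$ do not all come from complex projective varieties, even if one considers only completions of discrete groups.

**Contents**

1. Introduction
2. Notations
3. A nilpotent group attached to a number field
4. Fiber products on which a line bundle becomes trivial
5. Abelian varieties with multiplication by $K$
6. Construction of the surfaces
7. Recovering $K$ from the fundamental group
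8. Proof of Theorem 1.1
9. An example and lifting to characteristic zero

## 1. Introduction

Let $\Gamma$ be a finitely generated group and let $p$ be a prime or $0$. Write $\Gamma^{(p')}$ for the inverse limit of the finite quotients of $\Gamma$ of order prime to $p$ (of all finite quotients if $p=0$). Say that $\Gamma$ *occurs in characteristic $p$* if $\Gamma^{(p')}$ is the prime-to-$p$ étale fundamental group of a smooth projective variety over an algebraically closed field of characteristic $p$. By Grothendieck's specialization theorem, a group which occurs in characteristic $0$ occurs in all large characteristics. The problem treated here is the converse. Is a group which occurs in characteristic $p$ accounted for by a complex projective variety? Is this so at least when it occurs for infinitely many $p$?

The answer to both questions is no. Let $K$ be a totally imaginary number field which contains no CM field. In §3 we attach to $K$ an explicit torsion free nilpotent group $\Gamma_K$, a central extension of a free abelian group of finite rank by $\mathbb Z^3$.

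**Theorem 1.1.** *(i) $\Gamma_K$ occurs in characteristic $p>0$ if and only if $[K_v:\mathbb Q_p]$ is even for every place $v$ of $K$ above $p$.*

*(ii) When this condition holds, there is a smooth projective surface over $\bar{\mathbb F}_p$ whose entire étale fundamental group is isomorphic to $\Gamma_K^{(p')}$.*

*(iii) No smooth proper variety over an algebraically closed field of characteristic $0$ has the same pro-$l$ fundamental group as $\Gamma_K$ for almost all primes $l$.*

*(iv) The field $K$ may be chosen so that the condition in (i) holds for any one given prime. For each $\epsilon>0$ it may also be chosen so that the condition holds for a set of primes of density greater than $1-\epsilon$.*

The group $\Gamma_K$ is designed to record an abelian variety of dimension $\frac12[K:\mathbb Q]$ with an action of $K$, and to record no polarization of it. Such an abelian variety is necessarily supersingular, and it exists exactly for the primes in (i) (§5). To pass from the abelian variety to a variety with the required fundamental group, we use fiber products over projective space to kill three Chern classes (§4 and §6). In the other direction, §7 extracts the abelian variety from the Albanese variety of any variety with the right pro-$l$ fundamental groups. The theorem is proved in §8. The last section gives an example, draws the consequences for lifting, and states the question which remains.

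Arapura [Ar] showed that a number of the known restrictions on Kähler groups hold for prime-to-$p$ fundamental groups in characteristic $p$. Theorem 1.1 shows that the two classes of groups are nonetheless different. The closest earlier result in this direction is due to Esnault, Srinivas and Stix [E-S-S]. They found varieties whose full fundamental group lacks a discrete finiteness property enjoyed in characteristic zero; the failure is seen on a cover whose Galois group has order divisible by $p$. The groups in (ii) do have that property, since they are completions of discrete groups. Van Dobben de Bruyn [vDdB] used endomorphisms of supersingular abelian varieties to construct non-liftable varieties, and Hu and Zhang [Hu-Zh] obtain obstructions to lifting from étale cohomology rings.

Two ideas are borrowed from complex geometry. Voisin [Vo] encoded an endomorphism which cannot act on a complex abelian variety in a topological invariant. That fiber products of abelian varieties over projective space have non-abelian nilpotent fundamental groups comes from work of Sommese and Van de Ven [So-VdV], Campana [Ca], and Carlson and Toledo [Ca-To]. Section 4 is a relative version of their construction in characteristic $p$.

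## 2. Notations

Varieties are connected. "Almost all" means all but finitely many.

$p=$ a prime number, $k=\bar{\mathbb F}_p$, and $l=$ a prime different from $p$.

$\hat{\mathbb Z}'=\prod_{l\ne p}\mathbb Z_l$ and $\mathbb A'=\hat{\mathbb Z}'\otimes\mathbb Q$. An isomorphism $\hat{\mathbb Z}'(1)\simeq\hat{\mathbb Z}'$ over $k$ is fixed.

$\pi_1(X)=$ the étale fundamental group of $X$. Base points are suppressed.

$G^{(l)}=$ the pro-$l$ completion of a discrete or profinite group $G$.

$K=$ a totally imaginary number field which contains no CM field.

$2g=[K:\mathbb Q]$. Since imaginary quadratic fields are CM fields, $g\ge2$.

$\mathfrak o=$ the ring of integers of $K$, and $\mathfrak o^*=\operatorname{Hom}(\mathfrak o,\mathbb Z)$.

$\theta=$ an element of $\mathfrak o$ with $K=\mathbb Q(\theta)$ and $\operatorname{Tr}_{K/\mathbb Q}\theta\neq0$.

$E=$ a supersingular elliptic curve over $k$.

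For an abelian variety $A$ over $k$: $A^\vee$ is the dual, $TA=\prod_{l\neq p}T_lA$, $V_lA=T_lA\otimes\mathbb Q$, and $\operatorname{End}^0(A)=\operatorname{End}(A)\otimes\mathbb Q$. If $A$ is supersingular, then $\pi_1(A)=TA$.

$e_L=$ the alternating form on $TA$ which corresponds to $c_1(L)\in H^2(A,\hat{\mathbb Z}')=\bigwedge^2\operatorname{Hom}(TA,\hat{\mathbb Z}')$, for a line bundle $L$ on $A$.

## 3. A nilpotent group attached to a number field

Let $M$ be a module over a commutative ring $R$ and let $\omega=(\omega_1,\dots,\omega_r)$ be a tuple of alternating forms on $M$. Denote by $H(M,\omega)$ the set $M\times R^r$ with the group law
$$(v,t)(v',t')=(v+v',\ t+t'+\omega(v,v')).$$
The commutator of $(v,t)$ and $(v',t')$ is $(0,2\omega(v,v'))$, and $(v,t)^n=(nv,nt)$.

For $j=1,2,3$ set $m_j=3g\cdot2^j$, and let $\eta_j$ be the standard symplectic form on $\mathbb Z^{4m_j}$. Write elements of
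$$\Lambda=\mathfrak o\oplus\mathfrak o^*\oplus\mathfrak o^*\oplus\mathbb Z^{4m_1}\oplus\mathbb Z^{4m_2}\oplus\mathbb Z^{4m_3}$$
as $v=(x,y,z,u_1,u_2,u_3)$, and define
$$\begin{aligned}
\omega_1(v,v')&=y(x')-y'(x)+\eta_1(u_1,u_1'),\\
\omega_2(v,v')&=y(\theta x')-y'(\theta x)+\eta_2(u_2,u_2'),\\
\omega_3(v,v')&=z(x')-z'(x)+\eta_3(u_3,u_3').
\end{aligned}\tag{3.1}$$

**Definition 3.1.** $\Gamma=\Gamma_K=H(\Lambda,\omega)$, where $\omega=(\omega_1,\omega_2,\omega_3)$.

**Lemma 3.2.** *(i) $\Gamma^{(p')}=H(\Lambda\otimes\hat{\mathbb Z}',\omega)$ and $\Gamma^{(l)}=H(\Lambda\otimes\mathbb Z_l,\omega)$.*

*(ii) Every open subgroup of $H(\Lambda\otimes\mathbb A',\omega)$ contains an open subgroup isomorphic to $\Gamma^{(p')}$.*

*(iii) $H^1(\Gamma^{(l)},\mathbb Q_l)=\operatorname{Hom}(\Lambda,\mathbb Q_l)$, and the kernel of the cup product $\bigwedge^2H^1(\Gamma^{(l)},\mathbb Q_l)\to H^2(\Gamma^{(l)},\mathbb Q_l)$ has basis $\omega_1,\omega_2,\omega_3$.*

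*(iv) Over any field of characteristic $0$, a linear combination of $\omega_1,\omega_2,\omega_3$ is a non-zero multiple of $\omega_j$ if and only if its rank lies between $4m_j$ and $4m_j+6g$.*

*Proof.* (i) The set of $n$-th powers in $\Gamma$ is the kernel of reduction modulo $n$. Its index is a power of $n$, and it lies in every normal subgroup of index $n$.

(ii) For $n$ prime to $p$, the map $(v,t)\mapsto(nv,n^2t)$ is an automorphism of $H(\Lambda\otimes\mathbb A',\omega)$. The images of $\Gamma^{(p')}$ under these maps form a basis of open neighborhoods of the identity.

(iii) Set $\Lambda_l=\Lambda\otimes\mathbb Z_l$. The central extension $\Gamma^{(l)}\to\Lambda_l$ gives an exact sequence of continuous cohomology groups with coefficients in $\mathbb Q_l$,
$$0\to H^1(\Lambda_l)\to H^1(\Gamma^{(l)})\to\operatorname{Hom}(\mathbb Z_l^3,\mathbb Q_l)\to H^2(\Lambda_l)\to H^2(\Gamma^{(l)}).$$
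Here $H^2(\Lambda_l)=\bigwedge^2H^1(\Lambda_l)$, and the $j$-th coordinate function on $\mathbb Z_l^3$ is sent to $\pm2\omega_j$. The $\omega_j$ are linearly independent.

(iv) Let $J$ be the set of $j$ for which the coefficient of $\omega_j$ is non-zero. The combination is the orthogonal sum of its restriction to $\mathfrak o\oplus\mathfrak o^*\oplus\mathfrak o^*$ and of multiples of the $\eta_j$. Its rank is therefore $\rho+24g\sum_{j\in J}2^{j-1}$ with $0\le\rho\le6g$. This number determines $J$. $\square$

## 4. Fiber products on which a line bundle becomes trivial

On a power $P=E^m$, let $M$ denote the exterior tensor product of $m$ copies of $\mathcal O_E(3\cdot0)$. It is very ample, and $e_M$ is three times a unimodular form.

**Proposition 4.1.** *Let $S$ be a smooth projective variety over $k$ of dimension $d\ge2$, and let $L$ be a line bundle on $S$. Set $P=E^{2d}$. There is a smooth closed subvariety $X\subset S\times P\times P$ of dimension $2d$ such that:*

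*(i) $L\boxtimes M\boxtimes M^{-1}$ is trivial on $X$.*

*(ii) $\pi_1(X)\to\pi_1(S\times P\times P)$ is surjective, and its kernel is the product of a quotient of $\hat{\mathbb Z}'$ and a finite $p$-group.*

The proposition will be applied in the following form. Let $A$ be a supersingular abelian variety of dimension $d\geq2$ with line bundles $L_1,\dots,L_r$. Set
$$P_j=E^{2^jd},\qquad\tilde A=A\times\prod_{j=1}^r(P_j\times P_j).$$
Let $\tilde L_j$ be the pullback to $\tilde A$ of the bundle $L_j\boxtimes M\boxtimes M^{-1}$ on $A\times P_j\times P_j$, and write $\tilde e=(e_{\tilde L_1},\dots,e_{\tilde L_r})$.

**Corollary 4.2.** *Some open subgroup of $H(T\tilde A,\tilde e)$ is the fundamental group of a smooth projective variety over $k$ of dimension $2^rd$.*

*Proof.* Set $X_0=A$. Apply the proposition to $X_{j-1}$ and the pullback of $L_j$ to obtain $X_j\subset X_{j-1}\times P_j\times P_j$. Then $X=X_r$ is a subvariety of $\tilde A$ on which every $\tilde L_j$ is trivial. The map $\pi_1(X)\to\pi_1(\tilde A)=T\tilde A$ is surjective. Its kernel has a filtration by closed normal subgroups
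$$1=C_0\subset C_1\subset\dots\subset C_r=C,$$
in which each $C_i/C_{i-1}$ is the product of a quotient of $\hat{\mathbb Z}'$ and a finite $p$-group.

Regarded as a $2$-cocycle on $T\tilde A$, the form $e_{\tilde L_j}$ represents $2c_1(\tilde L_j)$. For $n$ prime to $p$ this class vanishes in $H^2(X,\mathbb Z/n)$, hence in the subgroup $H^2(\pi_1(X),\mathbb Z/n)$. So the central extension of $\pi_1(X)$ by $(\mathbb Z/n)^r$ defined by $\tilde e$ splits. The splittings form a finite set. Passing to the inverse limit over $n$ gives a continuous homomorphism
$$\rho:\pi_1(X)\to H(T\tilde A,\tilde e)$$
which lifts the surjection onto $T\tilde A$.

The subgroup $\rho(C)\subset(\hat{\mathbb Z}')^r$ contains all the commutators $2\tilde e(v,v')$. Taking $v,v'\in T(P_j\times P_j)$ shows that it contains an open subgroup of the $j$-th factor. Thus $\rho(C)$ is open in $(\hat{\mathbb Z}')^r$, and $\rho$ has open image.

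Set $D_i=\rho(C_i)$. Each $D_i/D_{i-1}$ is a quotient of $\hat{\mathbb Z}'$. For every $l$ the rank of the $l$-part of $D_i$ rises from $0$ to $r$ in $r$ steps of size at most one, so each step has size exactly one. Hence $D_i/D_{i-1}\simeq\hat{\mathbb Z}'$, and $C_i/C_{i-1}\to D_i/D_{i-1}$ has finite kernel. It follows that $\operatorname{Ker}(\rho)$ is finite. An open subgroup of $\pi_1(X)$ which meets $\operatorname{Ker}(\rho)$ trivially defines an étale cover of $X$ with the required property. $\square$

*Proof of Proposition 4.1.* Set $B=S\times P$ and $n=\dim B=3d$. Write $L=N_1\otimes N_2^{-1}$ with $N_1$ and $N_2$ very ample, and let $U_i=H^0(B,N_i\boxtimes M)$. Let $\mathbf P$ be the projective space whose space of linear forms is $U_1\oplus U_2$. It contains disjoint linear subspaces $\mathbf P_1$ and $\mathbf P_2$, and $U_i$ embeds a copy $B_i$ of $B$ in $\mathbf P_i$.

The complement of $\mathbf P_1\cup\mathbf P_2$ is a $\mathbb G_m$-bundle over $\mathbf P_1\times\mathbf P_2$ on which $\mathcal O(1,-1)$ becomes trivial. Let $Y$ be its restriction to
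$$S\times P\times P=B_1\times_SB_2\subset\mathbf P_1\times\mathbf P_2.$$
Then $Y$ is a smooth locally closed subvariety of $\mathbf P$ of dimension $5d+1$, with closure contained in $Y\cup B_1\cup B_2$. It is smooth over $S$, with fibers $Y_s$ of dimension $4d+1$. The pullback of $L\boxtimes M\boxtimes M^{-1}$ to $Y$ is trivial.

Choose general linear forms $h_i=(f_i,-f_i')\in U_1\oplus U_2$ for $0\le i\le n$, and let $X\subset Y$ be their common zero scheme. The $h_i$ have no common zero on $B_1\cup B_2$. Therefore $X$ is projective, and $f=(f_i)$ and $f'=(f_i')$ are morphisms $B\to\mathbb P^n$. By Bertini's theorem $X$ is smooth of pure dimension $2d$. The bundle projection identifies it with the closed subscheme
$$\{(s,a,b):f(s,a)=f'(s,b)\}\subset S\times P\times P.$$
Thus (i) holds.

Consider next the fibers of $X\to S$. Let $Z$ be the set of points $t\in X$ at which the differentials of the $h_i$ along the fiber $Y_s$ through $t$ are linearly dependent. Linear forms generate the $1$-jets on $Y_s$ at $t$. So for fixed $t\in Y$, the tuples $(h_i)$ with $t\in Z$ have codimension
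$$(n+1)+(4d+1-n)=4d+2.$$
For general $(h_i)$ we get $\dim Z\le(5d+1)-(4d+2)=d-1$.

Each fiber $X_s$ is non-empty, because the $h_i$ have a common zero on the closure of $Y_s$. It is cut out of $Y_s$ by $3d+1$ equations, so each of its components has dimension at least $d$ and is not contained in $Z$. Hence $X_s$ is a generically smooth local complete intersection of pure dimension $d$, and in particular it is reduced. Since $X$ and $S$ are smooth, $X\to S$ is flat.

Fix a point $s\in S$ outside the image of $Z$. The fiber $F=X_s$ is smooth of dimension $d$. It is the fiber product of the two maps $f(s,\cdot)$ and $f'(s,\cdot)$ from $P$ to $\mathbb P^n$, each of which is given by sections of $M$. By Lemma 4.3 below $F$ is connected. The Stein factorization of a proper flat morphism with reduced geometric fibers is étale over the base [Gr1, X.1.2]. So all fibers are connected, $X$ is connected, and [Gr1, X.1.4] gives an exact sequence
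$$\pi_1(F)\to\pi_1(X)\to\pi_1(S)\to1.$$
Compare this with $\pi_1(S\times P\times P)=\pi_1(S)\times\pi_1(P\times P)$. Since $\pi_1(F)\to\pi_1(P\times P)$ is surjective by Lemma 4.3, so is the map in (ii). The kernel of the latter is a quotient of the kernel of the former, and the lemma completes the proof. $\square$

**Lemma 4.3.** *Let $d\ge2$ and $P=E^{2d}$. Suppose that two morphisms $P\to\mathbb P^{3d}$, each given by sections of $M$, have a fiber product $F$ which is smooth of pure dimension $d$. Then $F$ is connected, $\pi_1(F)\to\pi_1(P\times P)$ is surjective, and the kernel is the product of a quotient of $\hat{\mathbb Z}'$ and a finite $p$-group.*

*Proof.* We use Deligne's form of the connectedness theorem [Fu-La, Theorem 9.2 and its proof]:

> If $V$ is a connected complex projective manifold, $h:V\to\mathbb P^n\times\mathbb P^n$ is finite, and $\dim V\ge n+2$, then the inverse image of the diagonal is connected, and its topological fundamental group is a central extension of that of $V$ by a cyclic group.

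Lift $E$, and with it $P$ and $M$, to the Witt vectors $W(k)$. Sections of $M$ lift because $H^1(P,M)=0$. Hence the two morphisms lift, and the lifts are finite because $M$ is ample. Their fiber product is locally defined by $3d$ equations in a smooth $W(k)$-scheme, and its closed fiber is smooth of codimension $3d$. So it is smooth and proper over $W(k)$.

Descend the geometric generic fiber to a subfield of $\mathbb C$ and apply Deligne's theorem, noting that $4d\ge3d+2$. It follows that $F$ is connected. The specialization map on fundamental groups is surjective, and is bijective on prime-to-$p$ quotients [Gr1, X.2.4 and X.3.9]. Therefore $\pi_1(F)$ is topologically finitely generated and nilpotent. Write
$$\pi_1(F)=G'\times G_p,$$
where $G_p$ is pro-$p$ and $G'$ has order prime to $p$. Then $G'$ maps onto $\pi_1(P\times P)=T(P\times P)$ with procyclic kernel.

We must show that $G_p$ is finite. The first Betti number of $F$ is $8d$ or $8d+1$, and it is even. So $\operatorname{Alb}(F)\to P\times P$ is an isogeny, and $\operatorname{Alb}(F)$ has $p$-rank zero. Thus $H^1(F,\mathbb Q_p)=0$ and $G_p$ has finite abelianization. A topologically finitely generated nilpotent pro-$p$ group with finite abelianization is finite. $\square$

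## 5. Abelian varieties with multiplication by $K$

The following is a standard consequence of Tate's work.

**Proposition 5.1.** *There is an abelian variety $B$ over $k$ of dimension $g$ with an embedding $K\subset\operatorname{End}^0(B)$ if and only if $[K_v:\mathbb Q_p]$ is even for all $v\mid p$. Any such $B$ is supersingular.*

*Proof.* Given $B$, choose a finite field $\mathbb F_q$ over which $B$ and its endomorphisms are defined, and let $\pi$ be the Frobenius endomorphism. As $V_lB$ is a faithful $K\otimes\mathbb Q_l$-module of dimension $2g$, it is free of rank one. Hence $K$ is its own centralizer in $\operatorname{End}^0(B)$, and $\pi\in K$.

The field generated by a Weil number is totally real or C M. Our hypothesis on $K$ excludes the second case, so $\pi^2=q$. By [Ta, Theorem 2(d)], $B$ is isogenous over $k$ to $E^g$. Thus $\operatorname{End}^0(B)=M_g(D)$, where $D$ is the quaternion algebra over $\mathbb Q$ ramified at $p$ and $\infty$.

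The existence of $B$ is therefore equivalent to the existence of an embedding of $K$ in $M_g(D)$. A field of degree $2g$ embeds in $M_g(D)$ exactly when it splits $D$. Since $K$ is totally imaginary, this is the stated condition at $p$. $\square$

## 6. Construction of the surfaces

**Proposition 6.1.** *Suppose that $[K_v:\mathbb Q_p]$ is even for all $v\mid p$. Then $\Gamma^{(p')}$ is the fundamental group of a smooth projective surface over $k$.*

*Proof.* Take $B$ as in Proposition 5.1, and an integer $N>0$ with $N\theta\in\operatorname{End}(B)$. Let $\mathcal P$ be the Poincaré bundle on $B\times B^\vee$. On $A=B\times B^\vee\times B^\vee$ consider
$$L_1=\operatorname{pr}_{12}^*\mathcal P,\qquad L_2=\operatorname{pr}_{12}^*(N\theta\times1)^*\mathcal P,\qquad L_3=\operatorname{pr}_{13}^*\mathcal P.$$
Apply Corollary 4.2 with $d=3g$ and $r=3$. Then $P_j=E^{m_j}$, so $T(P_j\times P_j)$ has rank $4m_j$. We compare the forms $\tilde e$ with (3.1).

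Every $V_lB$ is free of rank one over $K\otimes\mathbb Q_l$. For almost all $l$ we have $\mathbb Z_l[N\theta]=\mathfrak o\otimes\mathbb Z_l$. This ring is a product of discrete valuation rings, so $T_lB$ is free of rank one over it. Hence there is a $K$-linear isomorphism of $\mathbb A'$-modules
$$TB\otimes\mathbb Q\simeq\mathfrak o\otimes\mathbb A'.$$
The Weil pairing then identifies $TB^\vee\otimes\mathbb Q$ with $\mathfrak o^*\otimes\mathbb A'$, and up to sign $e_{\mathcal P}$ becomes the form $y(x')-y'(x)$. So $e_{L_j}$ is $c_j$ times the restriction of $\omega_j$ to the first three summands of $\Lambda\otimes\mathbb A'$, for some $c_j\in\mathbb Q^*$.

The form attached to $M\boxtimes M^{-1}$ on $T(P_j\times P_j)$ is three times a unimodular alternating form. Rescaling half of a symplectic basis identifies it over $\mathbb A'$ with $c_j\eta_j$.

We obtain an isomorphism $T\tilde A\otimes\mathbb Q\simeq\Lambda\otimes\mathbb A'$ under which $e_{\tilde L_j}=c_j\omega_j$. Dividing the $j$-th central coordinate by $c_j$ embeds $H(T\tilde A,\tilde e)$ as an open subgroup of $H(\Lambda\otimes\mathbb A',\omega)$. By Corollary 4.2 and Lemma 3.2(ii), there is a smooth projective variety of dimension $24g$ whose fundamental group has an open subgroup isomorphic to $\Gamma^{(p')}$. Pass to the corresponding étale cover and cut it down to a surface by smooth hyperplane sections. The last step does not change the fundamental group [Gr2, XII.3.5]. $\square$

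## 7. Recovering $K$ from the fundamental group

In this section $X$ is not assumed to arise from the construction above.

**Proposition 7.1.** *Let $X$ be a smooth projective variety over $k$ with $\pi_1(X)^{(l)}\simeq\Gamma^{(l)}$ for almost all $l$. Then there is an abelian variety $B$ over $k$ of dimension $g$ with $K\subset\operatorname{End}^0(B)$.*

Let $X\to A$ be the Albanese morphism. It identifies $\bigwedge^2H^1(X,\mathbb Q_l)$ with $H^2(A,\mathbb Q_l)$, the space of alternating forms on $V_lA$. Define
$$\mathcal N_l=\operatorname{Ker}\big(H^2(A,\mathbb Q_l)\to H^2(X,\mathbb Q_l)\big).$$
The map $H^i(\pi_1(X)^{(l)},\mathbb Q_l)\to H^i(X,\mathbb Q_l)$ is bijective for $i=1$ and injective for $i=2$. This follows from the Hochschild–Serre sequence, because the maximal pro-$l$ cover of $X$ has no first cohomology with coefficients in $\mathbb Z/l^a$. By Lemma 3.2(iii), for almost all $l$ we may therefore identify
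$$V_lA=\Lambda\otimes\mathbb Q_l,\qquad\mathcal N_l=\mathbb Q_l\omega_1\oplus\mathbb Q_l\omega_2\oplus\mathbb Q_l\omega_3.\tag{7.1}$$
These identifications come from abstract isomorphisms of groups. The next lemma relates them to the geometry of $A$.

**Lemma 7.2.** *There is a prime $l$ satisfying (7.1) for which each line $\mathbb Q_l\omega_j$ is spanned by an element of $NS(A)\otimes\mathbb Q$.*

*Proof.* Choose a finite field $\mathbb F_q$ over which $X\to A$ is defined. Let $F$ be the splitting field over $\mathbb Q$ of the characteristic polynomial of Frobenius on $H^1(A,\mathbb Q_l)$. This polynomial is independent of $l$. For every embedding of $F$ in $\mathbb C$, complex conjugation sends each root $\alpha$ to $q/\alpha$. It therefore defines a central element $c\in\operatorname{Gal}(F/\mathbb Q)$. By Chebotarev's theorem there is a prime $l$ satisfying (7.1) which is unramified in $F$ and has Frobenius element $c$.

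The Frobenius endomorphism preserves $\mathcal N_l$ and the ranks of alternating forms. By Lemma 3.2(iv) it preserves each line $\mathbb Q_l\omega_j$. Its eigenvalue $\lambda_j$ on this line lies in $\mathbb Q_l$ and is a product of two of the roots $\alpha$. By the choice of $l$, an element of $F$ which lies in $\mathbb Q_l$ is fixed by $c$. Hence
$$\lambda_j=c(\lambda_j)=q^2/\lambda_j.$$
Thus $\mathcal N_l$ consists of Tate classes over $\mathbb F_{q^2}$. Tate's theorem for divisors on abelian varieties [Ta, Theorem 4] gives $\mathcal N_l\subset NS(A)\otimes\mathbb Q_l$. Since $NS(X)\otimes\mathbb Q_l$ injects into $H^2(X,\mathbb Q_l)$, we conclude that
$$\mathcal N_l=\mathcal N\otimes\mathbb Q_l,\qquad\text{where }\mathcal N=\operatorname{Ker}\big(NS(A)\otimes\mathbb Q\to NS(X)\otimes\mathbb Q\big).$$

We still have to show that the three lines are defined over $\mathbb Q$. Let $\Omega$ be an algebraic closure of $\mathbb Q_l$. Using a polarization, view $\mathcal N$ as a subspace of the semisimple algebra $R=\operatorname{End}^0(A)$. The rank of $w\in\mathcal N\otimes\Omega$ as a form equals its rank as an endomorphism of $V_lA\otimes\Omega$.

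The character of $R$ on $V_lA$ takes rational values [Mu, §19, Theorem 4]. So the $R\otimes\Omega$-module $V_lA\otimes\Omega$ is isomorphic to its twist by any automorphism $\tau$ of $\Omega$. Consequently $w$ and $(1\otimes\tau)w$ have the same rank. By Lemma 3.2(iv), the line $\Omega\omega_j\subset\mathcal N\otimes\Omega$ is stable under every $\tau$. The fixed field of $\operatorname{Aut}(\Omega)$ is $\mathbb Q$, so this line is spanned by an element of $\mathcal N$. $\square$

*Proof of Proposition 7.1.* Fix $l$ as in the lemma. We work with abelian varieties up to isogeny. They form a semisimple abelian category on which $V_l$ is exact and faithful. Identify $V_lA^\vee$ with the space of linear forms on $V_lA$. The lemma provides morphisms $\phi_j:A\to A^\vee$ and scalars $a_j\in\mathbb Q_l^*$ with
$$\phi_j(v)=a_j\,\omega_j(v,\cdot)\qquad\text{for }v\in V_lA.$$

Let $I_j\subset A^\vee$ be the image of $\phi_j$. By (3.1), the spaces $V_lI_1$, $V_lI_2$ and $V_lI_3$ consist of the linear forms which depend only on $(x,y,u_1)$, on $(x,y,u_2)$, and on $(x,z,u_3)$ respectively. Set $B=I_1\cap I_3$. Then $V_lB$ consists of the forms which depend only on $x$, so that
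$$V_lB=\mathfrak o^*\otimes\mathbb Q_l.$$
In particular $\dim B=g$ and $B\subset I_2$.

Set $Q=A/(\operatorname{Ker}\phi_1+\operatorname{Ker}\phi_2)$. The coordinates $(x,y)$ identify $V_lQ$ with $(\mathfrak o\oplus\mathfrak o^*)\otimes\mathbb Q_l$. For $j=1,2$ let $\beta_j$ be the composition
$$B\subset I_j\xrightarrow{\ \phi_j^{-1}\ }A/\operatorname{Ker}\phi_j\longrightarrow Q.$$
For $\xi\in V_lB$, the formulas (3.1) give
$$\beta_1(\xi)=(0,\ a_1^{-1}\xi),\qquad\beta_2(\xi)=(0,\ a_2^{-1}\,\xi\circ\theta^{-1}).$$
So $\beta_1$ and $\beta_2$ are injective and have the same image. The element $\psi=\beta_2^{-1}\beta_1\in\operatorname{End}^0(B)$ acts on $V_lB$ by $\xi\mapsto(a_2/a_1)\,\xi\circ\theta$.

The trace of $\psi$ is rational and equals $(a_2/a_1)\operatorname{Tr}_{K/\mathbb Q}\theta$. As $\theta$ has non-zero trace, $a_2/a_1\in\mathbb Q$. Thus $(a_1/a_2)\psi$ lies in $\operatorname{End}^0(B)$. It is a root of the minimal polynomial of $\theta$, and so generates a copy of $K$. $\square$

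## 8. Proof of Theorem 1.1

Proposition 6.1 gives part (ii) and the sufficiency of the condition in (i).

For the necessity, suppose that $\Gamma$ occurs in characteristic $p$. Spread the variety out to a smooth projective family over a finitely generated $\mathbb F_p$-algebra and take a closed geometric fiber. This does not change the prime-to-$p$ fundamental group [Gr1, X.3.9]. Now apply Propositions 7.1 and 5.1.

For (iii), suppose that such a variety exists. By Chow's lemma, resolution of singularities and the birational invariance of $\pi_1$, we may take it to be projective. Spread it out to a smooth projective family over a finitely generated $\mathbb Z$-algebra of characteristic zero. For every large prime $p$ this family has a fiber over $\bar{\mathbb F}_p$, and that fiber satisfies the hypothesis of Proposition 7.1. Taking $p$ completely split in $K$ contradicts Proposition 5.1.

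For (iv), first fix $p$. Choose a monic quartic in $\mathbb Z[t]$ which is irreducible modulo $p$, has an irreducible cubic factor modulo another prime, and has so large a constant term that it has no real root. Its Galois group is $\mathfrak S_4$. The quartic field $K$ which it defines is totally imaginary and has no quadratic subfield. It therefore contains no CM field, and $p$ is inert in it.

Next let $n\ge5$. Take for $K$ the splitting field of a polynomial of degree $n$ with Galois group $\mathfrak S_n$ and exactly four non-real roots. Complex conjugation is a non-trivial even permutation. So $K$ is totally imaginary and its quadratic subfield is real. Also $K$ is not a CM field, because $\mathfrak S_n$ has trivial center. Thus no normal subfield of $K$ is a CM field. Since the Galois closure of a CM field is a CM field, no subfield is one.

An unramified prime satisfies the condition in (i) exactly when its Frobenius element has even order. By Chebotarev's theorem, the density of the remaining primes is the proportion of permutations of odd order,
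$$\prod_{1\le j\le n/2}\Big(1-\frac1{2j}\Big).$$
This tends to $0$ as $n\to\infty$. $\square$

## 9. An example and lifting to characteristic zero

**Example 9.1.** The polynomial $t^4+t+1$ has no real root and has Galois group $\mathfrak S_4$. For the quartic field $K$ which it defines, $\Gamma_K$ is a central extension of $\mathbb Z^{348}$ by $\mathbb Z^3$. It occurs in characteristic $p>0$ exactly when $t^4+t+1$ has no root in $\mathbb Q_p$. These primes have density $3/8$. The group occurs in characteristics $2,7,13,31$, and does not occur in characteristics $0,3,5,11,17,19,23,29$.

**Corollary 9.2.** *For every prime $p$ there is a smooth projective surface $X$ over $\bar{\mathbb F}_p$ with the following properties.*

*(i) $\pi_1(X)$ is the prime-to-$p$ completion of a finitely generated nilpotent group.*

*(ii) No smooth proper variety whose prime-to-$p$ fundamental group is isomorphic to an open subgroup of $\pi_1(X)$ is the closed fiber of a smooth proper scheme over a Noetherian local domain of characteristic zero.*

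*In particular, (ii) applies to every smooth proper variety birational to a finite étale cover of $X$.*

*Proof.* Take $X$ as in Theorem 1.1(ii) and (iv). An open subgroup of $\Gamma^{(p')}=\prod_{l\neq p}\Gamma^{(l)}$ has pro-$l$ quotient $\Gamma^{(l)}$ for almost all $l$. By specialization the geometric generic fiber of a lifting would have the same pro-$l$ fundamental groups. This contradicts Theorem 1.1(iii). $\square$

**Remark 9.3.** The group $\Gamma_K$ is linear. By a theorem of Claudon [Cl], a linear Kähler group is the fundamental group of a complex projective manifold. So $\Gamma_K$ is not a Kähler group.

The groups $\Gamma_K$ never occur at the primes which split completely in $K$. They therefore leave the following undecided.

**Open question 9.4.** If a finitely presented group occurs in almost all characteristics $p>0$, must it occur in characteristic $0$?
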